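\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\tin}{t_{\rm init}}

\begin{document}

\begin{center}
{\Large\bf Global existence and propagation speed for the\\[1mm] Michelson--Sivashinsky flame equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
The Michelson--Sivashinsky equation $(\partial_t-\Delta)h=|\nabla h|^2+(-\Delta)^{1/2}h+f$ models a hydrodynamically unstable flame front. We show that, in every dimension, bounded Lipschitz data have global smooth solutions, with slope $O(\log^2t)$. For fronts of period $L$ under bounded forcing, the slope and the propagation speed are eventually $O(\log^2L)$, and arbitrarily weak forcing can produce a speed of this order. The upper bounds come from a maximum principle for second differences, closed by a Schauder estimate. For the unforced equation in one dimension we show that every periodic solution approaches the family of pole solutions exponentially fast, and travels at one of finitely many explicit speeds. None of these exceeds $1/4$, however large $L$ is.
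\end{quote}

\noindent{\bf Keywords:} Michelson--Sivashinsky equation, flame speed, pole decomposition, maximum principle, Schauder estimates.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020):} 35A01, 35B40, 35B41, 35B50, 35K58, 80A25.

\tableofcontents

\section{Introduction and scheme of proof}

\subsection{Introduction}

In the limit of weak thermal expansion, the position $h=h(t,x)\in\R$ of a premixed flame front over $x\in\R^d$ obeys the Michelson--Sivashinsky equation \cite{Siv,MS},
\begin{equation}\label{MS}
(\partial_t-\Delta)h=|\nabla h|^2+\Lambda h+f,\qquad h|_{t=0}=h_0,\qquad \Lambda:=(-\Delta)^{1/2}.
\end{equation}
The physical dimensions are $d=1,2$. The term $\Lambda h$ accounts for the Darrieus--Landau instability, and $f$ for external noise. The field $-2\nabla h$ solves a viscous Burgers equation with a backward diffusion of order one, which destroys the usual maximum principle. We address three questions.
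\begin{itemize}
\item Do solutions stay smooth when $d\ge2$?
\item When $d=1$ and $f=0$ there are explicit finite-dimensional families of solutions, the pole solutions. Do they govern the long-time behaviour of all periodic solutions? In particular, does the flame speed stay bounded as the period grows?
\item How fast can weak noise make a wide flame travel?
\end{itemize}

\noindent{\bf Assumptions.}
{\em\begin{itemize}
\item[(i)] (initial condition) $h_0$ is bounded and Lipschitz on $\R^d$.
\item[(ii)] (forcing) $|f|\le1$, and $f$ is smooth, with derivatives bounded on $[0,T]\times\R^d$ for each $T$.
\item[(iii)] (period) In the periodic case, $h_0$ and $f$ have period $L\ge2$ in each space variable. Otherwise we put $L=\infty$.
\end{itemize}}

\begin{Definition}
We set
\begin{equation}
\begin{gathered}
K_0:=1+\|h_0\|_\infty+\|\nabla h_0\|_\infty,\qquad \Theta(t):=\log\big(K_0\min(2+t,L)\big),\\
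K(t):=\Theta(t)\,\big(K_0+\Theta(t)\big).
\end{gathered}
\end{equation}
In the periodic case, the speed of a solution is $V:=\limsup_{t\to\infty}t^{-1}\max_xh(t,x)$, and
\begin{equation}
k_n:=2\pi n/L,\qquad \lambda_n:=k_n-k_n^2\qquad(n\in\Z).
\end{equation}
When $d=1$, an $n$-pole profile is the logarithm of a positive $L$-periodic trigonometric polynomial of degree $n$.
\end{Definition}

The derivative of an $n$-pole profile is meromorphic, with $n$ conjugate pairs of poles per period (counted with multiplicity). Our three theorems follow the order of the three questions.

\begin{Theorem}[all dimensions]\label{th:main}
Equation \eqref{MS} has a unique global mild solution, bounded in $W^{1,\infty}$ on bounded time intervals and smooth for $t>0$. With $C$ depending only on $d$, it satisfies:
\begin{itemize}
\item[(i)] (global estimates) for all $t\ge0$,
\begin{equation}
\|\nabla h(t)\|_\infty\le CK(t),\qquad \sup_xh(t,x)\le2K_0+CtK(t);
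\end{equation}
\item[(ii)] (large-time estimates) in the periodic case,
\begin{equation}\label{large}
\limsup_{t\to\infty}\Big(\|\nabla h(t)\|_\infty+\max_x\Lambda h(t,x)\Big)\le C\log^2L,\qquad V\le C\log^2L .
\end{equation}
\end{itemize}
\end{Theorem}

\begin{Theorem}[unforced flames]\label{th:poles}
Let $d=1$, $f=0$ and $L<\infty$. To each solution corresponds an integer $n$, $0\le n\le L/2\pi$, with the following properties.
\begin{itemize}
\item[(i)] (speed) Uniformly in $x$, $h(t,x)=\lambda_nt+O(\log t)$ as $t\to\infty$. The error is $O(1)$ if $L\notin2\pi\Z$. In particular
\begin{equation}
V=\lambda_n\le1/4 .
\end{equation}
\item[(ii)] (shape) For large $t$ there are $n$-pole profiles $p(t)$ such that $h(t)-p(t)\to0$ exponentially fast in every $C^j$ norm.
\end{itemize}
\end{Theorem}

\begin{Theorem}[weakly forced flames]\label{th:forced}
Let $d=1$ and $L<\infty$.
\begin{itemize}
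\item[(i)] There is an absolute constant $C$ such that $\|f\|_\infty\le e^{-CL\log^2L}$ implies $V\le\frac14+\frac1L$ for every solution.
\item[(ii)] If $0<\varepsilon\le1$ and $L\ge4\pi/\varepsilon$, there are an analytic $L$-periodic forcing $f=f(x)$ with $\|f\|_\infty\le\varepsilon$ and an $L$-periodic solution $h=Vt+\eta(x)$ such that
\begin{equation}
V\ge\frac1{144}\log^2\frac{\varepsilon L}{4\pi}.
\end{equation}
\end{itemize}
\end{Theorem}

A few remarks are in order.
\begin{enumerate}
\item (units) The equation $\partial_th=\nu\Delta h+\gamma\Lambda h+\mu|\nabla h|^2$, with $\nu,\gamma>0$ and $\mu\ne0$, reduces to \eqref{MS} in the units $\nu/\gamma$ for $x$, $\nu/\gamma^2$ for $t$ and $\nu/\mu$ for $h$. Our slope bounds thus deteriorate only logarithmically as $\nu\to0$.
\item (optimality) Some unforced solutions have speed $\max_n\lambda_n\ge\frac14-\pi^2/L^2$, see Section \ref{sec:poles}. The fronts of Theorem \ref{th:forced}(ii) solve \eqref{MS} in any dimension, so the bound on $V$ in \eqref{large} has the right order for every $d$.
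\item (noise) In one dimension, a long-time average speed above $1/4$ must be due to forcing or numerical error. On the other hand, the limits $\varepsilon\to0$ and $L\to\infty$ do not commute. A forcing with $|f|\le1$ can never make $V$ grow like a power of $L$.
\item (what is left open) We do not prove that unforced speeds are bounded uniformly in $L$ when $d\ge2$, nor that the profiles $p(t)$ become steady. We do not know whether $\log^2L$ is optimal for the maximal slope.
\end{enumerate}

The proof of Theorem \ref{th:poles} also locates the attractor and gives its dimension.

\begin{Corollary}\label{cor}
Let $d=1$, $f=0$, and let $N_L$ be the largest integer strictly less than $L/2\pi$. An $L$-periodic solution defined for all $t\le0$ with bounded slope is at all times an $n$-pole profile, for some $n\le N_L$. This covers every steadily propagating front. The global attractor in $C^1(\R/L\Z)$ modulo constants has Hausdorff and box dimension exactly $2N_L$.
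\end{Corollary}

We now turn to earlier work. Pole decompositions go back to Lee and Chen \cite{LC}. They were applied to \eqref{MS} by Thual, Frisch and H\'enon \cite{TFH}, who constructed steady fronts with aligned poles. The speeds $\lambda_n$ are the known speeds of steady pole solutions, whose linear stability was analysed by Vaynblat and Matalon \cite{VM}. Simulations in wide domains nevertheless show unsteady and faster fronts \cite{GS}. Whether this is intrinsic to the equation or caused by noise has been much discussed, see \cite{Jou,RAS,OGKP,Kar}; power laws in $L$ for the speed of noisy fronts are reported in \cite{OGKP}. To our knowledge, attraction to the pole family and saturation of the speed had not been proved for general data.

On the rigorous side, Granero-Belinch\'on and Hunter \cite{GH} used energy methods to obtain global solutions and compact attractors for a class of one-dimensional equations containing the derivative of \eqref{MS}. For $d\ge2$ the nonlinearity does not drop out of the energy balance. Ibdah \cite{Ibd} proved global regularity in all dimensions after replacing $\Lambda$ by $(-\Delta)^\alpha$ with $\alpha<\frac12$, which leaves out the equation itself. We know of no earlier large-data result for \eqref{MS} when $d\ge2$.

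Our method for Theorem \ref{th:main} comes from Unterberger's work on the viscous Burgers equation \cite{Unt}. There, energy estimates are replaced by the maximum principle for linear transport equations, and by Schauder estimates on the time scale fixed by the sup norm of the velocity. We also borrow the classical proof of semiconcavity by variation of paths \cite{CS}. A logarithmic loss accumulated over dyadic scales appears in the work of Khanin, Khmelev and Sobolevskii \cite{KKS} on Hamilton--Jacobi equations with bounded potentials.

\subsection{Scheme of proof}

For a bounded function $\varphi$ with bounded, $\frac12$-H\"older gradient, we write
\begin{equation}\label{defs}
\begin{gathered}
\delta_z\varphi(x):=\varphi(x+z)+\varphi(x-z)-2\varphi(x),\\
\sfb(\varphi):=\sup_{x,\ z\ne0}\frac{-\delta_z\varphi(x)}{|z|}\le2\|\nabla\varphi\|_\infty,\qquad
\sfR(\varphi):=\max\big(e,\ \osc\varphi,\ [\nabla\varphi]_{1/2}\big),
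\end{gathered}
\end{equation}
where $[\,\cdot\,]_{1/2}$ is the spatial H\"older seminorm. For some $c_d>0$,
\begin{equation}\label{Lambda}
\Lambda\varphi(x)=-c_d\int_{\R^d}\frac{\delta_y\varphi(x)}{|y|^{d+1}}\,dy .
\end{equation}

Let $b$ and $R$ be the suprema in time of $\sfb(h)$ and $\sfR(h)$. Only $O(\log R)$ dyadic scales matter, and each adds $O(b)$ to the slope and to the upper bound for $\Lambda h$. Conversely, a maximum principle shows that $b$ is bounded by the \emph{square root} of these quantities. This yields $b^2\lesssim b\log R$, and hence a slope $O(\log^2R)$. The Schauder estimate bounds $R$ by a power of the slope times a power of $\min(2+t,L)$, which closes the argument (Sections \ref{sec:initial} and \ref{sec:main}).

In one dimension the Fourier coefficients of $e^h$ solve a triangular linear system with constant diagonal $(\lambda_n)$. Its other entries are controlled for all time by Theorem \ref{th:main}, so the growth rate of $e^h$ must be a diagonal entry (Section \ref{sec:poles}). The fast fronts of Section \ref{sec:fast} are conformal images of steady pole solutions. The interpolation and Schauder estimates, which depend on nothing else in the paper, are postponed to Section \ref{sec:holder}.

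\medskip
{\em Notations.} $X\lesssim Y$ means $X\le CY$ with $C=C(d)$. Constants in $O(\cdot)$ in Section \ref{sec:poles} may depend on the solution. The mean over a period is $\langle\cdot\rangle$, and $\|\varphi\|_2^2:=\langle|\varphi|^2\rangle$.

\section{Initial estimates}\label{sec:initial}

A mild solution is a solution of
\begin{equation}\label{mild}
h(t)=e^{t\Delta}h_0+\int_0^t\Big(\Lambda e^{(t-s)\Delta}h(s)+e^{(t-s)\Delta}\big(|\nabla h|^2+f\big)(s)\Big)ds .
\end{equation}
The local theory is standard. By \eqref{kernel}, the right-hand side is a contraction of the ball of radius $2K_0$ in $L^\infty(0,\tin;W^{1,\infty})$, where
\[
\tin:=cK_0^{-2}
\]
and $c=c(d)\le1$ is small. The solution is unique, inherits periodicity from the data, and can be continued while its $W^{1,\infty}$ norm stays bounded. Repeated use of \eqref{kernel} gains half a derivative at each step. Hence $h$ is smooth, with all derivatives bounded on compact intervals of positive times. If $f=0$, the bounds at time $\tin$ depend only on $K_0$, on $d$ and on the order of the derivative. Here $K_0$ may be replaced by any larger number.

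We use the maximum principle in the following form. Let $w$ be bounded and continuous on $[s_0,t]\times\R^d$ and $C^{1,2}$ in the interior. Let $B$ be a bounded vector field, and let $\gamma$ be continuous and integrable on $(s_0,t)$. Then
\begin{equation}\label{MP}
(\partial_s-\Delta-B\cdot\nabla)w\ge-\gamma(s)\quad\Longrightarrow\quad
\inf w(t)\ge\inf w(s_0)-\int_{s_0}^t\gamma(s)\,ds .
\end{equation}

\begin{Lemma}[rough estimates]\label{lem:rough}
Let $h$ be a mild solution on $[0,T]$, with $T\ge\tin$, and let
\begin{equation}\label{M}
M:=\max\Big(\tin^{-1/2},\ \sup_{t\le T}\|\nabla h(t)\|_\infty\Big),\qquad \ell:=\min(2+T,L).
\end{equation}
Then, for $t\in[\tin,T]$,
\[
\|h(t)\|_\infty\lesssim(1+T)^2M^2,\qquad \sfR(h(t))\lesssim\ell^2M^2 .
\]
\end{Lemma}

\begin{proof}
We have $M\ge K_0$ and $M^{-2}\le\tin$. Proposition \ref{prop:schauder} gives $[\nabla h(t)]_{1/2}\lesssim M^{3/2}$ on $[\tin,T]$. Let $H$ be the supremum of $\|h(t)\|_\infty$ on this interval. Lemma \ref{lem:interp}(i) gives $\|\Lambda h\|_\infty\lesssim MH^{1/3}$. By \eqref{MP} with $B=0$, applied to $\pm h$,
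\[
H\lesssim K_0+T(M^2+MH^{1/3}).
\]
Young's inequality yields $H\lesssim M+TM^2+(TM)^{3/2}\lesssim(1+T)^2M^2$. Finally $\osc h\le2H$, and in the periodic case also $\osc h\le\sqrt d\,LM$.
\end{proof}

\section{Proof of the uniform estimates}\label{sec:main}

The key step is the following bound. In its proof, $\Lambda h$ must be bounded from above at a given point and from below at shifted points. A pointwise lower bound would cost one more logarithm. We avoid this loss by making the shift random.

\begin{Proposition}[second differences]\label{prop:second}
Let $h$ be a solution on $[0,T]$ and let $0<t_0\le T$. Suppose that $b\ge1$ and $R$ satisfy $\sfb(h(s))\le b$ and $\sfR(h(s))\le R$ for $s\in[t_0,T]$. Then, for $t\in[t_0,T]$ and $x,z\in\R^d$,
\begin{equation}\label{second}
-\delta_zh(t,x)\lesssim|z|\Big(\sqrt{b\log R}+\mathbf 1_{\{|z|>t-t_0\}}\|\nabla h(t_0)\|_\infty\Big).
\end{equation}
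\end{Proposition}

\begin{proof}
Fix $t$ and $z\ne0$. Put
\[
r:=|z|,\qquad \tau:=\frac r{\sqrt{b\log R}}\le r,\qquad s_0:=\max(t_0,t-\tau),\qquad \theta(s):=1-\frac{t-s}\tau .
\]
Let $\sigma$ be a uniform random sign and $\zeta$ an independent standard Gaussian vector in $\R^d$. For $s\in[s_0,t]$ define
\[
Z(s):=\theta\sigma z+\theta(1-\theta)r\zeta,\qquad w(s,x):=\E\,h(s,x+Z(s))-h(s,x).
\]
Then $w(t)=\frac12\delta_zh(t)$, $\E\dot Z=0$ and $\E|\dot Z|^2\le(1+d)r^2/\tau^2$.

Write $G:=\Lambda h+f$ and $p:=\nabla h(s,x+Z(s))$. By \eqref{MS},
\[
(\partial_s-\Delta)w=\E\big(|p|^2+\dot Z\cdot p\big)-|\nabla h|^2+\E\,G(s,x+Z)-G(s,x).
\]
Since $\dot Z$ is centred,
\[
\E\big(|p|^2+\dot Z\cdot p\big)=|\E p|^2+\E\big(|p-\E p|^2+\dot Z\cdot(p-\E p)\big)\ge|\E p|^2-\tfrac14\E|\dot Z|^2 .
\]
Moreover $|\E p|^2-|\nabla h|^2=B\cdot\nabla w$, where $B:=\E p+\nabla h$ is bounded.

To estimate the terms in $G$, apply Lemma \ref{lem:interp}(iii) with $\rho=\theta(1-\theta)r$ and the shifts $\pm\theta z$. The forcing contributes at most $2\le2b\log R$. Since $r^2/\tau^2=b\log R$, we obtain
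\[
(\partial_s-\Delta-B\cdot\nabla)w\ge-C\,b\log R\,\Big(1+\log\frac1{\theta(1-\theta)}\Big).
\]
The last factor has integral $3\tau$ over $[t-\tau,t]$. Therefore \eqref{MP} gives
\[
\inf w(t)\ge\inf w(s_0)-3Cr\sqrt{b\log R}.
\]
If $s_0=t-\tau$, then $w(s_0)=0$. Otherwise $s_0=t_0$, $r\ge\tau>t-t_0$, and $|w(t_0)|\lesssim r\|\nabla h(t_0)\|_\infty$. In both cases \eqref{second} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
(i) Let $T\ge\tin$ lie in the interval of existence, and let $M,\ell$ be as in \eqref{M}. By Lemma \ref{lem:rough}, $\sfR(h(t))\le R:=C\ell^2M^2$ on $[\tin,T]$. The number
\[
b:=\max\Big(1,\sup_{\tin\le t\le T}\sfb(h(t))\Big)
\]
is finite by \eqref{defs}. Proposition \ref{prop:second} with $t_0=\tin$ gives $b\lesssim K_0+\sqrt{b\log R}$, hence $b\lesssim K_0+\log R$. By Lemma \ref{lem:interp}(ii),
\begin{equation}\label{close}
\|\nabla h(t)\|_\infty,\ \ \sup_x\Lambda h(t,x)\ \lesssim\ (K_0+\log R)\log R,\qquad t\in[\tin,T].
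\end{equation}
The slope is at most $2K_0$ before $\tin$, and $\tin^{-1/2}\lesssim K_0$. Thus
\[
M\lesssim K_0\log^2(\ell M)\lesssim K_0(\ell M)^{1/2}.
\]
It follows that $M\lesssim K_0^2\ell$ and $\log R\lesssim\Theta(T)$. Now \eqref{close} bounds both the slope and $\sup_x\Lambda h$ by $CK(T)$.

Together with Lemma \ref{lem:rough}, this bounds the $W^{1,\infty}$ norm on bounded time intervals, so the solution is global. The upper bound for $h$ follows from \eqref{MP}, since $(\partial_t-\Delta-\nabla h\cdot\nabla)h\le CK(T)$ on $[\tin,T]$. For $t\le\tin$ both estimates follow from the local theory.

(ii) By (i), the numbers
\[
M_\infty:=\max\big(1,\limsup_{t\to\infty}\|\nabla h(t)\|_\infty\big),\qquad
b_\infty:=\max\big(1,\limsup_{t\to\infty}\sfb(h(t))\big)
\]
are finite. Choose $t_0>1$ such that $\|\nabla h(t)\|_\infty\le2M_\infty$ and $\sfb(h(t))\le2b_\infty$ for $t\ge t_0-1$. By Proposition \ref{prop:schauder} and periodicity, $\sfR(h(t))\le R:=CL^2M_\infty^2$ for $t\ge t_0$.

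As $\delta_zh$ is periodic in $z$, the supremum defining $\sfb$ may be restricted to $|z|\le\sqrt d\,L$. For $t\ge t_0+\sqrt d\,L$ the last term in \eqref{second} is then absent. Hence $b_\infty\lesssim\sqrt{b_\infty\log R}$, that is, $b_\infty\lesssim\log R$. By Lemma \ref{lem:interp}(ii), both $M_\infty$ and $\limsup\max_x\Lambda h$ are $\lesssim\log^2R$. In particular $M_\infty\lesssim(LM_\infty)^{1/2}$, so $M_\infty\lesssim L$ and $\log R\lesssim\log L$. This proves the first bound in \eqref{large}. The second follows from \eqref{MP} as in (i).
\end{proof}

\section{Attraction to pole solutions}\label{sec:poles}

In this section $d=1$ and $L<\infty$. Let $\phi:=e^h=\sum_n\phi_n(t)e^{ik_nx}$ and
\[
m(t):=\langle h(t)\rangle,\qquad E_n(t):=\Big(\sum_{j\ge n}|\phi_j(t)|^2\Big)^{1/2}\quad(n\ge0).
\]

\begin{Lemma}[triangular structure]\label{lem:tri}
Suppose that $\|\partial_xh\|_\infty\le A$ and $\Lambda h\le A$ on an interval of times where $h$ is smooth. Let $F:=\|f\|_\infty$. For all $n\ge0$, and almost everywhere on that interval,
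\begin{align}
|\dot\phi_n-\lambda_n\phi_n|&\le2AE_{n+1}+2FE_0,\label{mode}\\
\dot E_n&\le\big(A+\max_{j\ge n}\lambda_j\big)E_n+2FE_0.\label{tail}
\end{align}
Moreover
\begin{equation}\label{size}
|h-m|\le AL,\qquad e^{m}\le E_0\le e^{m+AL}.
\end{equation}
\end{Lemma}

\begin{proof}
The function $\phi$ solves $\partial_t\phi=\partial_x^2\phi+g\phi+f\phi$, where $g:=\Lambda h$. In terms of the Fourier coefficients $\hat h_j$ of $h$, those of $g$ are $g_j=|k_j|\hat h_j$. The identity $\partial_x\phi=\phi\,\partial_xh$ reads $k_n\phi_n=\sum_jk_j\hat h_j\phi_{n-j}$. Subtracting it from $(g\phi)_n=\sum_j|k_j|\hat h_j\phi_{n-j}$ removes all terms with $j\ge0$ and doubles the others. Consequently
\begin{equation}\label{tri}
\dot\phi_n=\lambda_n\phi_n+2\sum_{j\ge1}g_{-j}\,\phi_{n+j}+(f\phi)_n .
\end{equation}
Since $\|g\|_2=\|\partial_xh\|_2\le A$ and $\|\phi\|_2\le2E_0$, the Cauchy--Schwarz inequality gives \eqref{mode}.

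Next let $\psi:=\sum_{l\ge n}\phi_le^{ik_lx}$ and $g^-:=\sum_{j\ge1}g_{-j}e^{-ik_jx}$. As $g$ is real with mean zero, $2\operatorname{Re}g^-=g$. Therefore
\[
2\operatorname{Re}\sum_{l\ge n}\sum_{j\ge1}g_{-j}\,\phi_{l+j}\overline{\phi_l}
=2\operatorname{Re}\langle g^-|\psi|^2\rangle=\langle g|\psi|^2\rangle\le AE_n^2 .
\]
Multiply equation \eqref{tri} of index $l$ by $\overline{\phi_l}$, sum over $l\ge n$ and take real parts. This gives \eqref{tail} where $E_n>0$. The function $E_n$ is locally Lipschitz, and its derivative vanishes almost everywhere on its zero set.

The first bound in \eqref{size} is clear. The others follow from Jensen's inequality $e^m\le\phi_0$ and from $\phi_0\le E_0\le\|\phi\|_2$.
\end{proof}

When $f=0$, \eqref{tail} recovers the invariance of the pole families \cite{LC,TFH}. If $h_0$ is an $n$-pole profile, then $E_{n+1}\equiv0$ and $\phi_n(t)=e^{\lambda_nt}\phi_n(0)$, so $V\ge\lambda_n$. With Theorem \ref{th:poles}, this shows that the speed $\max_n\lambda_n$ is attained.

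\begin{proof}[Proof of Theorem \ref{th:poles}]
By Theorem \ref{th:main}, Lemma \ref{lem:tri} applies on $[1,\infty)$ with some finite $A$ and with $F=0$. We also have
\begin{equation}\label{mean}
0\le\dot m=\langle(\partial_xh)^2\rangle\le A^2 .
\end{equation}

{\em Step 1 (the dominant mode).} Let $\mu_j:=\limsup_{t\to\infty}t^{-1}\log E_j(t)\in[-\infty,\infty)$. This sequence is nonincreasing, and tends to $-\infty$ by \eqref{tail}. By \eqref{size} and \eqref{mean}, $\mu_0=V\ge0$. Let $n$ be the largest index with $\mu_n=V$, and choose $\mu\ne\lambda_n$ with $\mu_{n+1}<\mu<V$. Then
\begin{equation}\label{dom}
E_{n+1}=O(e^{\mu t}),\qquad \limsup_{t\to\infty}t^{-1}\log|\phi_n|=V .
\end{equation}
By \eqref{mode}, $\dot\phi_n=\lambda_n\phi_n+O(e^{\mu t})$. Integrating this equation gives
\[
\phi_n(t)=\alpha e^{\lambda_nt}+O(e^{\mu t})
\]
for some $\alpha\in\mathbb C$. In view of \eqref{dom}, we must have $\alpha\ne0$ and $\lambda_n=V$. Since $V\ge0$, it follows that $k_n\le1$. Since $E_0\ge|\phi_n|$, \eqref{size} gives
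\begin{equation}\label{lower}
m(t)\ge Vt-O(1).
\end{equation}

{\em Step 2 (the lower modes).} We have $E_n=O(e^{Vt})$. Suppose that $E_{j+1}=O(t^qe^{Vt})$ for some $0\le j<n$ and $q\ge0$, and integrate \eqref{mode} for $\phi_j$.
\begin{itemize}
\item If $\lambda_j<V$, then $\phi_j=O(t^qe^{Vt})$.
\item If $\lambda_j>V$, then $\phi_j=\alpha'e^{\lambda_jt}+O(t^qe^{Vt})$, and $\alpha'=0$ because $\mu_0=V$.
\item If $\lambda_j=V$, then $\phi_j=O(t^{q+1}e^{Vt})$.
\end{itemize}
The last case requires $j+n=L/2\pi$. It occurs at most once, and never if $L\notin2\pi\Z$. By descending induction, $E_0=O(te^{Vt})$ in general and $E_0=O(e^{Vt})$ if $L\notin2\pi\Z$. With \eqref{size} and \eqref{lower}, this proves (i).

{\em Step 3 (the shape).} Let $P:=\sum_{|j|\le n}\phi_je^{ik_jx}$. By \eqref{dom} and \eqref{lower},
\[
\|e^{-m}(\phi-P)\|_2=O(e^{-(V-\mu)t}).
\]
The function $h-m$ is bounded in $W^{1,\infty}$ uniformly in time, and \eqref{MS} is invariant under adding constants. By the local theory, $h-m$ is therefore bounded in every $C^j$ for $t\ge2$. Hence $e^{-m}(\phi-P)$ is bounded in every Sobolev space $H^j$, and by interpolation it decays exponentially in every $C^j$. Since $e^{-m}\phi\ge e^{-AL}$, the polynomial $P$ is positive for large $t$. Its degree is then $n$, because $\alpha\ne0$. The profiles $p:=\log P$ satisfy (ii).
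\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $h$ have bounded slope on $(-\infty,0]$. By Proposition \ref{prop:schauder} and Lemma \ref{lem:interp}(i), $\Lambda h$ is bounded, so Lemma \ref{lem:tri} applies. By \eqref{mean} and \eqref{size}, $E_0$ is bounded on $(-\infty,0]$. For large $j$ the coefficient in \eqref{tail} is negative, and integration from $-\infty$ gives $E_j\equiv0$.

Let $n$ be the largest index with $\phi_n\not\equiv0$. By \eqref{mode}, $\phi_n=\alpha e^{\lambda_nt}$ with $\alpha\ne0$, and boundedness forces $\lambda_n\ge0$. Suppose that $n\ge1$ and $\lambda_n=0$. Then $m$ is bounded below by \eqref{size}. By \eqref{mean}, $\osc h\to0$ along some sequence of times tending to $-\infty$. Along it $\phi_n\to0$, a contradiction. Hence $k_n<1$, that is, $n\le N_L$.

On $C^1(\R/L\Z)$ modulo constants the semiflow is continuous. By Theorem \ref{th:main} and smoothing, it is compact for $t>0$, bounded sets have bounded orbits, and every orbit eventually stays in a fixed ball. Such a semiflow has a compact global attractor, equal to the union of its bounded complete orbits \cite{Hal}. We have just shown that it lies in the smooth $2N_L$-dimensional manifold
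\[
\mathcal M:=\{\log P:\ P>0,\ \deg P\le N_L,\ \langle P\rangle=1\}.
\]
On $\mathcal M$, system \eqref{tri} is a smooth ordinary differential equation for $\xi_j:=\phi_j/\phi_0$, $1\le j\le N_L$. It has the form $\dot\xi_j=\lambda_j\xi_j+O(|\xi|^2)$, with all $\lambda_j>0$. The flat front is thus a source in $\mathcal M$, and the attractor contains a neighbourhood of it in $\mathcal M$. Both dimensions equal $2N_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:forced}(i)]
By Theorem \ref{th:main}(ii), Lemma \ref{lem:tri} applies at large times with $A=C\log^2L$. Let $N$ be the least integer with $k_N\ge1+\sqrt A$. Then $N\lesssim L\log L$, and $\lambda_j\le-A$ for $j\ge N$. Put
\[
X_n:=|\phi_n|\quad(0\le n<N),\qquad X_N:=E_N,\qquad Q:=2+4AL,\qquad Y:=\sum_{n=0}^NQ^nX_n .
\]
For $n\le N$ we have $E_n\le X_n+\dots+X_N$, and in particular $E_0\le Y$. By \eqref{mode} and \eqref{tail},
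\[
\dot X_n\le\tfrac14X_n+2A\sum_{n<j\le N}X_j+2FY\qquad(0\le n\le N).
\]
Summing with the weights $Q^n$ gives
\[
\dot Y\le\Big(\frac14+\frac{2A}{Q-1}+4Q^NF\Big)Y .
\]
Here $2A/(Q-1)\le1/(2L)$ and $\log(8LQ^N)\lesssim L\log^2L$. If the constant in the hypothesis on $F$ is large enough, then $\dot Y\le(\frac14+\frac1L)Y$. The claim follows from $e^m\le E_0\le Y$ and \eqref{size}.
\end{proof}

\section{Fast fronts under weak forcing}\label{sec:fast}

We first recall the steady fronts of \cite{TFH} on the real line, and prove the estimate we need for them. Fix $N\ge1$. The function
\[
\sum_j(y_j-\log y_j)-2\sum_{j<l}\log(y_l^2-y_j^2)
\]
tends to $+\infty$ at infinity and at the boundary of the set $\{0<y_1<\dots<y_N\}$. At a minimum,
\begin{equation}\label{equil}
\frac1{y_j}+\sum_{l\ne j}\frac{4y_j}{y_j^2-y_l^2}=1,\qquad j=1,\dots,N.
\end{equation}
With these $y_j$, define
\[
U(x):=\sum_j\frac{2x}{x^2+y_j^2},\qquad W(x):=\sum_j\frac{2y_j}{x^2+y_j^2},\qquad S(x):=\sum_j\frac2{x+y_j}.
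\]

\begin{Lemma}[steady fronts on the line]\label{lem:line}
One has $U'+U^2=W$ and $|x^2U'(x)|\le2N$ on $\R$. Furthermore
\begin{equation}\label{S}
S(a)\ge\frac1{144}\log^2\frac Na\qquad(1\le a\le N).
\end{equation}
\end{Lemma}

\begin{proof}
Let $U_j$ be the $j$-th term of $U$. Then
\[
U_j'+U_j^2=\frac2{x^2+y_j^2},\qquad
U_jU_l=\frac4{y_j^2-y_l^2}\Big(\frac{y_j^2}{x^2+y_j^2}-\frac{y_l^2}{x^2+y_l^2}\Big)\quad(j\ne l).
\]
Summing and using \eqref{equil} gives $U'+U^2=W$. From $|U_j'|\le2/(x^2+y_j^2)$ we get $|x^2U'|\le2N$, and also $U'\le U$ for $x\ge1$.

Multiplying \eqref{equil} by $y_j$ and summing gives $\sum_jy_j=N(2N-1)$. For $1\le x\le N$, Jensen's inequality and a termwise comparison then yield
\[
\frac23\le\frac{2N}{x+2N}\le S\le U+W\le U^2+2U .
\]
On this range, therefore, $U\ge\frac14$ and $S\le9U^2$.

Let $I(x):=\int_x^\infty U(s)\,ds/s$. Since $s^2+y^2\le(s+y)^2\le2(s^2+y^2)$ for $s,y>0$, we have $S\le I\le2S$. Thus $I\le18U^2$ on $[1,N]$, and
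\[
-x\frac{d}{dx}\sqrt I=\frac U{2\sqrt I}\ge\frac1{\sqrt{72}} .
\]
Integration from $a$ to $N$ gives $I(a)\ge\frac1{72}\log^2(N/a)$, and \eqref{S} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:forced}(ii)]
Let $a:=L/\pi\ge4/\varepsilon$ and $N:=\lfloor\varepsilon a^2/2\rfloor$. Then $N/a\ge\varepsilon a/4\ge1$. With $q:=e^{2\pi ix/L}$, set
\[
\beta(x):=a\tan\frac xa=ia\,\frac{1-q}{1+q},\qquad\text{so that}\quad \beta'=1+\frac{\beta^2}{a^2}.
\]
On the real line $U-iW=\sum_j2/(x+iy_j)$. Hence
\[
(U-iW)\circ\beta=\sum_j\frac{-2i(1+q)}{(y_j+a)+(y_j-a)q}=-iS(a)+\sum_{n\ge1}c_nq^n .
\]
The series converges in a disc of radius larger than $1$, because $|y_j-a|<y_j+a$. The real-analytic periodic function $\eta:=\operatorname{Re}\sum_{n\ge1}c_nq^n/(ik_n)$ satisfies
\[
\eta'=U\circ\beta,\qquad \Lambda\eta=\operatorname{Im}\sum_{n\ge1}c_nq^n=S(a)-W\circ\beta .
\]
Define the analytic function $f:=S(a)-\eta''-(\eta')^2-\Lambda\eta$. Then $h=S(a)t+\eta$ solves \eqref{MS}. By Lemma \ref{lem:line}, away from the poles of $\beta$,
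\[
f=-(\beta'-1)\,U'\circ\beta=-\frac{\beta^2\,U'\circ\beta}{a^2},\qquad |f|\le\frac{2N}{a^2}\le\varepsilon .
\]
This bound extends to all $x$ by continuity. The lower bound on $V=S(a)$ follows from \eqref{S} and $N/a\ge\varepsilon L/4\pi$.
\end{proof}

\section{H\"older estimates}\label{sec:holder}

For $\rho>0$ let $\varphi_\rho(x):=\E\,\varphi(x+\rho\zeta)$, with $\zeta$ a standard Gaussian vector.

\begin{Lemma}[interpolation estimates]\label{lem:interp}
Let $\varphi$ be bounded, with bounded and $\frac12$-H\"older gradient. Let $b\ge\max(1,\sfb(\varphi))$ and $R\ge\sfR(\varphi)$. Then:
\begin{itemize}
\item[(i)] $\|\Lambda\varphi\|_\infty\lesssim(\osc\varphi)^{1/3}[\nabla\varphi]_{1/2}^{2/3}$;
\item[(ii)] $\|\nabla\varphi\|_\infty\lesssim b\log R$ and $\sup\Lambda\varphi\lesssim b\log R$;
\item[(iii)] for $0<\rho\le r$, $|z|\le r$ and $x\in\R^d$,
\[
\Lambda\varphi(x)-\Lambda\varphi_\rho(x+z)\lesssim b\log R\,\Big(1+\log\frac r\rho\Big).
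\]
\end{itemize}
\end{Lemma}

\begin{proof}
Split \eqref{Lambda} as $\Lambda=\Lambda^{<r}+\Lambda^{>r}$, according to whether $|y|<r$ or $|y|\ge r$. We have
\begin{equation}\label{diff}
|\delta_y\varphi|\le2\min\big(\osc\varphi,\ [\nabla\varphi]_{1/2}|y|^{3/2}\big).
\end{equation}

(i) By \eqref{diff}, $|\Lambda\varphi|\lesssim r^{1/2}[\nabla\varphi]_{1/2}+r^{-1}\osc\varphi$ for every $r>0$. Optimize in $r$.

(ii) Fix $x$ and a unit vector $v$, and let $D(r):=(\varphi(x+rv)-\varphi(x))/r$. Then
\[
D(r)-D(2r)=-\frac{\delta_{rv}\varphi(x+rv)}{2r}\le\frac b2 .
\]
Also $v\cdot\nabla\varphi(x)\le D(R^{-2})+1$, and $D(r)\le1$ for $r\ge R$. Passing from $R^{-2}$ to a scale above $R$ takes $\lesssim\log R$ doublings. This proves the gradient bound.

Next use \eqref{diff} for $|y|\le R^{-2}$ and for $|y|\ge R$, and $-\delta_y\varphi\le b|y|$ in between. These majorants are nonnegative, so for every $r\in(0,\infty]$,
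\begin{equation}\label{trunc}
\Lambda^{<r}\varphi\lesssim\int_0^{R^{-2}}\frac{R\,ds}{s^{1/2}}+\int_{R^{-2}}^R\frac{b\,ds}s+\int_R^\infty\frac{R\,ds}{s^2}\lesssim b\log R .
\end{equation}

(iii) Let $M:=\|\nabla\varphi\|_\infty$ and $\chi:=\varphi-\varphi_\rho(\cdot+z)$. The quantity to be bounded equals
\[
\Lambda^{<r}\varphi(x)-\Lambda^{<r}\varphi_\rho(x+z)+\Lambda^{>r}\chi(x).
\]
The first term is covered by \eqref{trunc}. Since $\|\nabla^2\varphi_\rho\|_\infty\lesssim M/\rho$, we have $|\delta_y\varphi_\rho|\lesssim M\min(|y|^2/\rho,|y|)$, and the second term is $\lesssim M(1+\log(r/\rho))$. Since $\|\chi\|_\infty\lesssim Mr$, the third is $\lesssim M$. We conclude by (ii).
\end{proof}

It remains to prove the Schauder estimate. The heat kernel $\Gamma$ at time $1$ satisfies $\|\delta_y\Gamma\|_{L^1}\lesssim\min(1,|y|^2)$, so $\Lambda\Gamma\in L^1$ by \eqref{Lambda}. Scaling, interpolation and the semigroup property give, for $\mathcal D=\nabla$ or $\mathcal D=\Lambda$,
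\begin{equation}\label{kernel}
s^{1/4}[e^{s\Delta}\varphi]_{1/2}+s^{1/2}\|\mathcal De^{s\Delta}\varphi\|_\infty+s^{3/4}[\mathcal De^{s\Delta}\varphi]_{1/2}\lesssim\|\varphi\|_\infty .
\end{equation}
As in \cite{Unt}, we work on the time scale $M^{-2}$ on which a drift of size $M$ balances diffusion.

\begin{Proposition}[Schauder estimate]\label{prop:schauder}
Let $M\ge1$, and let $h$ be a mild solution on $[t-M^{-2},t]$ with $|\nabla h|\le M$ there. Then
\[
[\nabla h(t)]_{1/2}\lesssim M^{3/2}.
\]
\end{Proposition}

\begin{proof}
Let $\tau:=M^{-2}$. Restarting \eqref{mild} at time $t-\tau$ and differentiating,
\[
\nabla h(t)=e^{\tau\Delta}\nabla h(t-\tau)+\int_0^\tau\Big(\Lambda e^{s\Delta}\nabla h(t-s)+\nabla e^{s\Delta}\big(|\nabla h|^2+f\big)(t-s)\Big)ds .
\]
By \eqref{kernel}, $[\nabla h(t)]_{1/2}\lesssim\tau^{-1/4}M+\tau^{1/4}(M+M^2+1)\lesssim M^{3/2}$.
\end{proof}

\begin{thebibliography}{99}\small

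\bibitem{CS} P. Cannarsa, C. Sinestrari. {\em Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser (2004).

\bibitem{GH} R. Granero-Belinch\'on, J. K. Hunter. {\em On a nonlocal analog of the Kuramoto--Sivashinsky equation}, Nonlinearity {\bf 28} (2015).

\bibitem{GS} S. Gutman, G. I. Sivashinsky. {\em The cellular nature of hydrodynamic flame instability}, Physica D {\bf 43} (1990).

\bibitem{Hal} J. K. Hale. {\em Asymptotic behavior of dissipative systems}, Amer. Math. Soc. (1988).

\bibitem{Ibd} H. Ibdah. {\em Strong solutions to a modified Michelson--Sivashinsky equation}, Commun. Math. Sci. {\bf 19} (2021).

\bibitem{Jou} G. Joulin. {\em On the hydrodynamic stability of curved premixed flames}, J. Physique {\bf 50} (1989).

\bibitem{Kar} V. Karlin. {\em Cellular flames may exhibit a nonmodal transient instability}, Proc. Combust. Inst. {\bf 29} (2002).

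\bibitem{KKS} K. Khanin, D. Khmelev, A. Sobolevskii. {\em On the velocities of Lagrangian minimizers}, Moscow Math. J. {\bf 5} (2005).

\bibitem{LC} Y. C. Lee, H. H. Chen. {\em Nonlinear dynamical models of plasma turbulence}, Physica Scripta {\bf T2} (1982).

\bibitem{MS} D. M. Michelson, G. I. Sivashinsky. {\em Nonlinear analysis of hydrodynamic instability in laminar flames II. Numerical experiments}, Acta Astronautica {\bf 4} (1977).

\bibitem{OGKP} Z. Olami, B. Galanti, O. Kupervasser, I. Procaccia. {\em Random noise and pole dynamics in unstable front propagation}, Phys. Rev. E {\bf 55} (1997).

\bibitem{RAS} M. Rahibe, N. Aubry, G. I. Sivashinsky. {\em Stability of pole solutions for planar propagating flames}, Phys. Rev. E {\bf 54} (1996).

\bibitem{Siv} G. I. Sivashinsky. {\em Nonlinear analysis of hydrodynamic instability in laminar flames I. Derivation of basic equations}, Acta Astronautica {\bf 4} (1977).

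\bibitem{TFH} O. Thual, U. Frisch, M. H\'enon. {\em Application of pole decomposition to an equation governing the dynamics of wrinkled flame fronts}, J. Physique {\bf 46} (1985).

\bibitem{Unt} J. Unterberger. {\em Global existence for strong solutions of viscous Burgers equation. (1) The bounded case}, arXiv preprint (March 2015).

\bibitem{VM} D. Vaynblat, M. Matalon. {\em Stability of pole solutions for planar propagating flames, I and II}, SIAM J. Appl. Math. {\bf 60} (2000).

\end{thebibliography}

\end{document}
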